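\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\calO}{\mathcal O}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Transcendence of $p$-adic values of hypergeometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary [11J91, 11J61]; Secondary [33C05, 14G22, 14F30]}
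\keywords{Hypergeometric series, exceptional set, $p$-adic transcendence,
rigid geometry.}
\maketitle

\section{Introduction}

The Gauss series with rational parameters,
\[F(z)=F(a,b;c;z)=\sum_{n\ge0}\frac{(a)_n(b)_n}{(c)_n\,n!}\,z^n,\]
is the basic example of a $G$-function in the sense of Siegel. By Euler's
integral, its complex value at an algebraic point is a quotient of periods of
abelian varieties. Wolfart \cite{Wo} applied W\"ustholz's analytic subgroup
theorem \cite{Wu} to these periods. Under some conditions on the parameters, he
showed that algebraic values force complex multiplication. By the work of
Cohen--W\"ustholz \cite{CW} and Edixhoven--Yafaev \cite{EY}, there are then
only finitely many such exceptional points, unless the monodromy is finite or
arithmetic. The same series can be summed in a $p$-adic field, and exceptional
values occur there too. For example,
$F(\frac1{12},\frac5{12};\frac12;\frac{1323}{1331})$ equals
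$\frac34\sqrt[4]{11}$ in $\RR$ \cite{BeW} and $\frac14\sqrt[4]{11}$ in $\QQ_7$
\cite{Beu}. The problem is to prove that the $p$-adic values are transcendental
away from points with complex multiplication.

This was known for the series attached to Tate curves. Bertrand's theorems on
Eisenstein series \cite{Ber} give the algebraic independence of the $p$-adic
values of $F(\frac12,\frac12;1;z)$ and its derivative; see also \cite{An1}. For
general parameters, Pad\'e approximation gives linear independence over a fixed
number field, at points that are very close to $0$ in terms of their height.
See \cite{DHK} for recent results of this kind. They do not give
transcendence. The $p$-adic analytic subgroup theorem \cite{Mat,FP} does not
apply either, because it concerns logarithms of algebraic points and not
periods.

In this article we prove the $p$-adic counterpart of Wolfart's theorem. It
holds for all irreducible hypergeometric equations with rational parameters,
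for all primes, including those dividing the denominators of the parameters,
and on the whole open disc of convergence. The path of integration in Euler's
formula is replaced by a rigid analytic map from part of a Fermat curve to the
hypergeometric curve. We show that convergence of the series already forces
this map to have a non-trivial reduction. The reduction is a homomorphism of
abelian varieties in characteristic $p$, and $F(\xi)$ is one of its crystalline
matrix coefficients. That values of this kind compare two liftings of one
variety is an idea going back to Dwork and Berthelot--Ogus \cite{BO}, and
Andr\'e \cite{An2} has applied it to values at CM points. We then use Baker's
method with division points, as in the complex theory of periods \cite{BW},
together with two $p$-adic Schwarz lemmas.

\medskip

Let $p$ be a prime, let $v$ be the valuation of $\Cp$ with $v(p)=1$, and fix an
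embedding $\Qb\subset\Cp$. We assume throughout that
\begin{equation}\label{irr}
a,b,c\in\QQ,\qquad c\notin\ZZ_{\le0},\qquad a,\ b,\ c-a,\ c-b\notin\ZZ.
\end{equation}
The last condition says that the hypergeometric equation is irreducible. For
$\alpha\in\QQ\setminus\ZZ_{\le0}$ put $e(\alpha)=1/(p-1)$ if $v(\alpha)\ge0$,
and $e(\alpha)=v(\alpha)$ otherwise. Then
\begin{equation}\label{poch}
v((\alpha)_n)=n\,e(\alpha)+O(\log n),
\end{equation}
so the open disc of convergence of $F$ is given by
$v(z)>e(1)+e(c)-e(a)-e(b)$. We call $\xi\in\Qb\setminus\{0,1\}$
\emph{admissible} if it lies in this disc. Then $F(\xi)$ and $F'(\xi)$ denote
the sums in $\Cp$.

Let $N$ be the least common denominator of $a,b,c$, and let $\zeta$ be a
primitive $N$-th root of unity. For $\xi\in\Qb\setminus\{0,1\}$ consider the
smooth projective curves
\begin{align*}
C_\xi&\colon\ y^N=x^{N(b-1)}(1-x)^{N(c-b-1)}(1-\xi x)^{-Na},\\
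X&\colon\ y^N=x^{N(b-1)}(1-x)^{N(c-b-1)}.
\end{align*}
The second may be disconnected. Both have the automorphism
$[\zeta]\colon y\mapsto\zeta y$. Let $A_\xi$ and $B$ be the quotients of their
Jacobians by the image of $\Phi_N([\zeta])$, where $\Phi_N$ is the cyclotomic
polynomial. They are \emph{$\zeta$-varieties}, that is, abelian varieties with
an action of $\ZZ[\zeta]$, and $\dim A_\xi=\varphi(N)$. We say that $\xi$ is
\emph{special} if $A_\xi$ is not simple as a $\zeta$-variety. In that case
$A_\xi$ is isogenous to a product of two abelian varieties with complex
multiplication by $\QQ(\zeta)$. This notion does not depend on $p$. The main
result is proved in \S\ref{sec:main}.

\medskip
\noindent{\bf Theorem A.} \emph{Let $\xi_1,\dots,\xi_m$ be admissible points
that are not special, and suppose that no two of the $A_{\xi_i}$ are isogenous
as $\zeta$-varieties. Then the $p$-adic numbers
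\[1,\ F(\xi_1),\ F'(\xi_1),\ \dots,\ F(\xi_m),\ F'(\xi_m)\]
are linearly independent over $\Qb$. In particular, $F(\xi)$ is transcendental
at every admissible point that is not special.}
\medskip

The next theorem, proved in \S\ref{sec:exc}, describes the exceptions. We call
$(a,b,c)$ \emph{arithmetic} if, for some $j$ prime to $N$, the projective
monodromy group of the equation with parameters $(ja,jb,jc)$ has a subgroup of
finite index conjugate to an arithmetic Fuchsian group. We write $\Hom_\zeta$
for $\ZZ[\zeta]$-linear homomorphisms.

\medskip
\noindent{\bf Theorem B.} {\itshape
\begin{enumerate}
\item If $c\in\ZZ$, then no admissible point is special.
\item If $F$ is not an algebraic function and $(a,b,c)$ is not arithmetic,
then there are only finitely many special points.
\item Let $c\notin\ZZ$ and let $\xi$ be admissible. If $F(\xi)\in\Qb^\times$,
then $\Hom_\zeta(A_\xi,B)\neq0$.
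\item Let $0<a<c<1$ and $0<b<c$, and let $\xi$ be admissible. If
$\Hom_\zeta(A_\xi,B)\ne0$, then $F(\xi)\in\Qb$.
\end{enumerate}}

\section{Background material}

\subsection{Abelian varieties and vector extensions}
Let $\calO$ be the valuation ring of $\Cp$. Abelian varieties in characteristic
zero are defined over $\Qb$, and their reduction is taken over a sufficiently
large finite extension of $\QQ_p$. We write $H^1(A)=H^1_\dR(A/\Qb)$. If $A$ has
good reduction $\bar A$, viewed over $\overline{\mathbb F}_p$, then
$H^1(A)\otimes\Cp=H^1_\cris(\bar A)\otimes\Cp$ by \cite{BO}. Homomorphisms of
reductions therefore act on these spaces.

Let $0\to V_A\to A^\natural\to A\to0$ be the universal vector extension. One
has $\Hom(A^\natural,\Ga)=0$. We identify a class $\eta\in H^1(A)$ with the
invariant differential on $A^\natural$ that represents its pull-back, and so
with a linear form on $\Lie A^\natural$. If $A$ has good reduction, then
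$\widehat A^\natural$ denotes the $p$-adic completion of the universal
extension of the abelian scheme over $\calO$, and $V_A(\calO)$ denotes its
vector part. We use three known facts.

\smallskip
\noindent(V1) \emph{The universal extension is a crystal} \cite[Ch.~II]{MM}.
Let $J$ and $A$ have good reduction, and let $\gamma\colon\bar J\to\bar A$ be a
homomorphism. After multiplication by a power of $p$, it lifts modulo $p^2$
\cite[Lemma 1.1.3]{Ka}. The induced map of universal extensions then lifts to a
homomorphism $h\colon\widehat J^\natural\to\widehat A^\natural$, and
$h^*\eta=\gamma^*\eta$ for all $\eta\in H^1(A)$.

\smallskip
\noindent(V2) \emph{The Hodge--Tate map} \cite{Co}. Let $J$ have good
reduction. For $t=(t_k)\in T_pJ$, choose lifts
$\tilde t_k\in\widehat J^\natural(\calO)$. There is a unique
$\theta(t)\in V_J(\calO)$ congruent to $p^k\tilde t_k$ modulo $p^kV_J(\calO)$
for all $k$. The map $\theta$ is additive, and its image spans $V_J(\Cp)$.

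\smallskip
\noindent(V3) \emph{Uniformization} \cite{BL2,CI}. Let $A$ be totally
degenerate, so that $A^\an=\TT/\Lambda$ for a torus $\TT$ and a lattice
$\Lambda$. Then $A^{\natural,\an}=(\TT\times V_A)/\Lambda$, where $\Lambda$ is
embedded by $\lambda\mapsto(\lambda,\mu(\lambda))$ for a homomorphism $\mu$.
A line bundle on $A$ is given by a factor of automorphy
$c_\lambda\chi_\lambda(t)$. Here $\lambda\mapsto\chi_\lambda$ is a homomorphism
to the character group of $\TT$, and $v(c_\lambda)$ is a polynomial of degree
at most two in $\lambda$.

\smallskip
In the situation of (V3), let $\gamma$ be a cocharacter of $\TT$. We define
$\langle\eta,\gamma\rangle\in\Cp$ by
$(\gamma,0)^*\eta=\langle\eta,\gamma\rangle\,dx/x$.

\subsection{Rigid geometric input}
Let $U$ be an open subset of the Berkovich space of a smooth projective curve
over $\Cp$. A point $\tau\in U$ of type~2 has a smooth projective residue curve
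$Y_\tau$. Let $H(\tau)$ be the direct limit of $H^1_\dR(U')$ over the
neighborhoods $U'$ of $\tau$. By the semistable reduction theorem \cite{BL1},
basic wide opens form a basis of such neighborhoods. Hence $H(\tau)$ is the
direct limit of the first rigid cohomology groups of the dense open subsets of
$Y_\tau$. It contains $H^1_\cris(Y_\tau)\otimes\Cp$ as the subspace of classes
with no residues; see \cite{CI,LS}.

\begin{lem}\label{lem:curve}
Let $\psi\colon U\to A^\an$ be a morphism to an abelian variety, and let
$\eta\in H^1(A)\otimes\Cp$.
\begin{enumerate}
\item Suppose $A$ has good reduction. For each $\tau$ of type~$2$, the
reduction of $\psi$ defines a homomorphism
$\gamma_\tau\colon\Jac Y_\tau\to\bar A$, and $\psi^*\eta=\gamma_\tau^*\eta$ in
$H(\tau)$. If all the $\gamma_\tau$ vanish, then $\psi^*\eta=0$ in
$H^1_\dR(U)$.
\item Suppose $A$ is totally degenerate. If the class of $\psi^*\eta$ in
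$H(\tau)$ has no residues, then it is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Every affinoid in $U$ has a strictly semistable formal model on which
$\psi$ extends to a morphism to the completed abelian scheme. The components of
its special fibre correspond to points of type~2. For an affinoid neighborhood
of $\tau$, we may arrange that $Y_\tau$ is one of them. This gives a morphism
$\bar\psi\colon Y_\tau\to\bar A$, and hence $\gamma_\tau$. On the tube of
$Y_\tau$, which is a neighborhood of $\tau$, the map $\psi$ specializes to
$\bar\psi$. Its graph thus lies in the tube of the graph of $\bar\psi$. So
$\psi^*$ is the pull-back by $\bar\psi$ in rigid cohomology, by the
construction of that pull-back \cite{LS}.

If all $\gamma_\tau$ vanish, then all components of all these models are
contracted. Each connected component of $U$ is then mapped into one residue
class of $A$. This is an open polydisc, and its $H^1_\dR$ is zero.

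(2) On a simply connected neighborhood of $\tau$, the map $\psi$ lifts to
$\TT$. So $\psi^*\eta$ is a linear combination of classes $df_i/f_i$ with $f_i$
invertible. Scale the $f_i$ to have absolute value $1$ at $\tau$. After a
change of basis of the character group, the divisors of their reductions
$\bar f_i$ are zero for $i\le i_0$ and linearly independent for $i>i_0$. If
there are no residues, only indices $i\le i_0$ occur. For these, $f_i$ is a
constant times $1+g_i$, with $|g_i|<1$ near $\tau$. Thus
$df_i/f_i=d\log(1+g_i)$ is exact.
\end{proof}

\subsection{The hypergeometric curves}
Up to isogeny, $\zeta$-varieties form a semisimple category. Twice the
dimension of a $\zeta$-variety is a multiple of $\varphi(N)$, in any
characteristic, and all primitive $N$-th roots of unity occur with the same
multiplicity as eigenvalues of $[\zeta]$ on $H^1$. We write $H^1_\zeta$ for the
eigenspace with eigenvalue $\zeta$. Put
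\[\omega=y\,dx,\quad \omega'=\frac{ax}{1-\xi x}\,y\,dx\quad\text{on }C_\xi,
\qquad\qquad \omega_0=y\,dx\quad\text{on }X.\]

\begin{lem}\label{lem:prym}
\begin{enumerate}
\item The classes $\omega,\omega'$ form a basis of $H^1_\zeta(A_\xi)$. The
variety $A_\xi$ has dimension $\varphi(N)$, and it either has good reduction or
is totally degenerate.
\item Let $c\notin\ZZ$. Then $\omega_0$ is a basis of $H^1_\zeta(B)$. The
variety $B$ has dimension $\varphi(N)/2$, is simple as a $\zeta$-variety, and
has good reduction.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{irr}, the exponents of $y$ on $C_\xi$ at $x=0,1,1/\xi,\infty$ are not
integers. Hence $\omega$ and $\omega'$ have no residues. Moreover,
$H^1_\zeta(A_\xi)=H^1_\zeta(C_\xi)$ is the cohomology of a rank one connection
with non-trivial monodromy at four points, so it has dimension~$2$. Suppose
that $\alpha\omega+\beta\omega'=d(gy)$ with $g\in\Qb(x)$. Compare orders at
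each point, using again that the exponents are not integers. One finds that $g$
is a polynomial of degree at most $1$ that vanishes at $0$ and $1$. So $g=0$
and $\alpha=\beta=0$. The same argument applies to $X$, with three points.

The ring $\ZZ[\zeta]$ acts on the character group of the toric part of the
reduction of a $\zeta$-variety. The toric rank is therefore a multiple of
$\varphi(N)$. The remaining assertions follow from the dimensions.
\end{proof}

\section{Euler's integral without a path}\label{sec:euler}

In this section $\xi$ is an admissible point. Put
\[r_-=e(1)-e(a)-v(\xi),\qquad r_+=e(b)-e(c).\]
The condition that $\xi$ lies in the disc of convergence is exactly $r_-<r_+$.
By \eqref{poch}, the binomial series $(1-\xi x)^{-a}$ converges for $v(x)>r_-$.
Since $\xi$ is an ordinary point of the hypergeometric equation and $F\neq0$,
we have
\begin{equation}\label{nonzero}
(F(\xi),F'(\xi))\ne(0,0).
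\end{equation}

Suppose first that $c\notin\ZZ$. Let $U\subset X^\an$ be the preimage of the
disc $v(x)>r_-$. For an analytic function $g=\sum g_nx^n$ on this disc, put
\[I(g)=\sum g_nm_n,\qquad m_n=(b)_n/(c)_n.\]
The sum converges, because $v(m_n)=nr_++O(\log n)$.

\begin{lem}\label{lem:exact}
In $H^1_\dR(U)$ we have $g\,\omega_0=I(g)\,\omega_0$, and $\omega_0\ne0$.
\end{lem}

\begin{proof}
Define an operator $\delta$ by $d\big(x(1-x)gy\big)=\delta(g)\,\omega_0$. Then
$\delta(x^n)=(n+b)x^n-(n+c)x^{n+1}$. It follows that $I\circ\delta=0$, and that
\[x^n-m_n=-\delta(q_n),\qquad q_n=\sum_{i<n}\frac{m_n}{(i+b)m_i}\,x^i.\]
Let $r_-<r<r_+$. On the disc $v(x)\ge r$ we have $v(q_n)\ge nr-O(\log n)$,
while $v(g_n)+nr$ grows at least linearly. So $\sum g_nq_n$ converges on
$v(x)>r_-$. This proves the first assertion.

Suppose that $\omega_0$ is the differential of a meromorphic function on $U$.
Projecting to the $\zeta$-eigenspace, we get $\omega_0=d(gy)$ with $g$
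meromorphic on the disc. Comparison of orders shows that $g$ has no poles, that
it vanishes at $0$, and that it vanishes at $1$ if $1$ lies in the disc. Thus
$g=x(1-x)g_1$ with $g_1$ analytic, and $\delta(g_1)=1$. Applying $I$ gives
$0=1$.
\end{proof}

\begin{prop}\label{prop:good}
Let $c\notin\ZZ$. Then $A_\xi$ has good reduction, and there is a non-zero
$\gamma\in\Hom_\zeta(\bar B,\bar A_\xi)\otimes\QQ$ such that
\[\gamma^*\omega=F(\xi)\,\omega_0,\qquad\gamma^*\omega'=F'(\xi)\,\omega_0.\]
\end{prop}

\begin{proof}
The formula $(x,y)\mapsto(x,\,y(1-\xi x)^{-a})$ defines a morphism
$U\to C_\xi^\an$. Together with Abel--Jacobi maps for $C_\xi$ and $X$, it gives
morphisms $\psi_1\colon U\to A_\xi^\an$ and $\psi_2\colon U\to B^\an$. We have
$I((1-\xi x)^{-a})=F(\xi)$ and $I(ax(1-\xi x)^{-a-1})=F'(\xi)$. So
Lemma~\ref{lem:exact} gives
\begin{equation}\label{rel}
\psi_1^*\omega=F(\xi)\,\psi_2^*\omega_0,\qquad
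\psi_1^*\omega'=F'(\xi)\,\psi_2^*\omega_0
\end{equation}
in $H^1_\dR(U)$, and $\psi_2^*\omega_0\ne0$.

By Lemma~\ref{lem:curve}(1), there is a point $\tau\in U$ at which the
reduction $\gamma_2\colon\Jac Y_\tau\to\bar B$ of $\psi_2$ is non-zero. Define
\[\Gamma_2\colon(\Jac Y_\tau)^N\to\bar B,\qquad
(P_j)\mapsto\sum_j[\zeta]^j\gamma_2(P_j).\]
Its image is a non-zero $\zeta$-variety, so by dimension it is all of $\bar B$.
Hence $\Gamma_2^*\omega_0\neq0$. Since $\omega_0$ is an eigenvector, also
$\gamma_2^*\omega_0\ne0$. Thus $\psi_2^*\omega_0$ is a non-zero class in
$H(\tau)$ with no residues. If $A_\xi$ were totally degenerate, then
\eqref{rel} and Lemma~\ref{lem:curve}(2) would contradict \eqref{nonzero}. So
$A_\xi$ has good reduction.

Let $\gamma_1$ be the reduction of $\psi_1$ at $\tau$, and define $\Gamma_1$
from it as above. The image $Z\subset\bar A_\xi\times\bar B$ of
$(\Gamma_1,\Gamma_2)$ is a $\zeta$-variety that surjects onto $\bar B$. By
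\eqref{rel}, the classes $\omega-F(\xi)\omega_0$ and $\omega'-F'(\xi)\omega_0$
vanish on $Z$. So $H^1_\zeta(Z)$ is spanned by $\omega_0$, and
$\dim Z=\dim\bar B$. Therefore $Z\to\bar B$ is an isogeny, and $Z$ is the graph
of the required $\gamma$. It is non-zero by \eqref{nonzero}.
\end{proof}

When $c$ is an integer, an annulus takes the place of $U$.

\begin{prop}\label{prop:toric}
Let $c\in\ZZ$. Then $A_\xi$ is totally degenerate, and its torus has a non-zero
cocharacter $\gamma$ such that
\[\langle\omega,\gamma\rangle=u\,F(\xi),\qquad
\langle\omega',\gamma\rangle=u\,F'(\xi).\]
Here $u\in\Qb^\times$ does not depend on $\xi$.
\end{prop}

\begin{proof}
Let $U$ be the annulus $r_-<v(x)<r_+$. Since $e(c)=e(1)$, the binomial series
$(1-1/x)^{c-b-1}$ converges on $U$. Fix $\epsilon$ with
$\epsilon^N=(-1)^{N(c-b-1)}$. Then
\[y=\epsilon\,x^{c-2}(1-1/x)^{c-b-1}(1-\xi x)^{-a}\]
is a section of $C_\xi\to\PP^1$ over $U$. It gives a morphism
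$\psi\colon U\to A_\xi^\an$. The residue of $\psi^*\omega$ on $U$ is
\[\epsilon\sum_{n\ge0}\frac{(a)_n\xi^n}{n!}\cdot
\frac{(1+b-c)_{n+c-1}}{(n+c-1)!}=u\,F(\xi),
\qquad u=\epsilon\,\frac{(1+b-c)_{c-1}}{(c-1)!}.\]
In the same way, the residue of $\psi^*\omega'$ is $uF'(\xi)$.

All residue curves of $U$ are rational. By Lemma~\ref{lem:curve}(1) and
\eqref{nonzero}, $A_\xi$ cannot have good reduction, so it is totally
degenerate. Since $U$ is simply connected, $\psi$ lifts to a map $(f_i)$ to the
torus. Let $n_i\in\ZZ$ be the residue of $df_i/f_i$, and put
$\gamma(x)=(x^{n_i})$. Then $\langle\eta,\gamma\rangle$ is the residue of
$\psi^*\eta$ for every $\eta$, and $\gamma\neq0$ by \eqref{nonzero}.
\end{proof}

\section{Main theorem}\label{sec:main}

We first show that a function with a zero of high order at the origin is very
small at the torsion points of order prime to $p$. We do this on
$\widehat J^\natural$ and on $\Gm$. We then apply these estimates to an
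auxiliary polynomial, and combine the result with \S\ref{sec:euler}.

\subsection{Two Schwarz lemmas}
The following estimate uses the interpolation basis of Mahler and Amice
\cite{Am}.

\begin{lem}\label{lem:mahler}
Let $g\in\calO\langle z_1,\dots,z_d\rangle$ have valuation at least $\nu$ on
$\ZZ^d$. Then, for each integer $j\ge0$, it has valuation at least
$(1-p^{-j})\nu$ on $p^j\calO^d$.
\end{lem}

\begin{proof}
The polynomials $P_m=\prod_iz_i(z_i-1)\cdots(z_i-m_i+1)$ form an orthonormal
basis of the Tate algebra. So $g=\sum a_mP_m$ with $a_m\in\calO$. The number
$m!\,a_m$ is an iterated difference of $g$ at $0$, whence $v(a_m)+v(m!)\ge\nu$.
For $z\in p^j\calO^d$ we have
\[v(P_m(z))\ge\sum_i\sum_{l=1}^j\lfloor m_i/p^l\rfloor\ge(1-p^{-j})\,v(m!),\]
because $\lfloor m_i/p^{l+j}\rfloor\le p^{-j}\lfloor m_i/p^l\rfloor$. Since
$v(a_m)\ge0$, every term $a_mP_m(z)$ has valuation at least $(1-p^{-j})\nu$.
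\end{proof}

The next proof uses the fact that multiplication by $p$ contracts the fibres of
a vector extension. Buium \cite{Bu} used this fact on $p$-jet spaces to count
torsion points on curves.

\begin{lem}\label{lem:schwarz1}
Let $J$ be an abelian variety with good reduction, and let $L_0$ be a line
bundle on $\bar J$. There are constants $\kappa_1,\kappa_2>0$ with the
following property.

Let $D\ge1$ and $T\ge\kappa_2D$. Let $\mathcal L$ be a line bundle on
$\widehat J^\natural$ whose reduction is the pull-back of $L_0^D$, and let $s$
be a section of $\mathcal L$. Suppose that, in integral local coordinates and a
local trivialization, the Taylor coefficients of $s$ at $0$ of order less than
$T$ have valuation at least $R$. Then
\[v(s(Q))\ge\min\big(R,\ \kappa_1T\sqrt{T/D}\big)\]
for every torsion point $Q\in\widehat J^\natural(\calO)$ of order prime to $p$.
\end{lem}

\begin{proof}
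By (V2), we can choose $e_1,\dots,e_d\in\theta(T_pJ)$ and an integer $k_0\geq0$
such that $p^{k_0}V_J(\calO)\subset\sum\calO e_i$. Let $k>k_0$, and put
$s_k=[p^k]^*s$. Let $\nu$ be the minimum of $v(s_k(x))$ over
$x\in\widehat J^\natural(\calO)$. Since $Q$ is divisible by $p^k$, we have
$v(s(Q))\ge\nu$. So we may assume that $\nu<R$.

Divide $s_k$ by a constant of valuation $\nu$ and reduce. We obtain a non-zero
section $\bar s_k$ of the pull-back of $[p^k]^*L_0^D$ to $\bar J^\natural$. It
has multiplicity at least $T$ at $0$, because $\nu<R$. The fibres of
$\bar J^\natural\to\bar J$ are affine spaces. Let $m$ be the largest degree of
$\bar s_k$ on a fibre.

We first bound $m$ from below. Compactify $\bar J^\natural$ to a projective
bundle over $\bar J$, with divisor $Z_\infty$ at infinity. The closure of the
divisor of $\bar s_k$ is numerically equivalent to $p^{2k}DL_0+mZ_\infty$. Its
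multiplicity at a point is at most its degree in a fixed projective embedding.
Hence
\begin{equation}\label{low}
T\le C_0(p^{2k}D+m),
\end{equation}
with $C_0>0$ depending only on $J$ and $L_0$.

We next bound $m$ from above. Choose $x\in\widehat J^\natural(\calO)$ reducing
into a fibre on which $\bar s_k$ is non-zero of degree $m$. Trivialize
$\mathcal L$ on the formal affine space $p^kx+V_J$, and write
\[g(z)=s(p^kx+z)=\sum g_\alpha z^\alpha\in\calO\langle z\rangle.\]
Since $g(p^kz)=s_k(x+z)$, there is an $\alpha$ with $|\alpha|=m$ and
$v(g_\alpha)+km=\nu$. So the minimum of $v(g)$ on $p^{k-1}V_J(\calO)$ is at
most $\nu-m$.

On the other hand, every $\theta(t)$ is divisible by $p^k$ in
$\widehat J^\natural(\calO)$, by (V2). Therefore $v(g)\ge\nu$ on $\sum\ZZ e_i$.
Apply Lemma~\ref{lem:mahler} to $g(\sum z_ie_i)$ with $j=k-1-k_0$. It gives
$v(g)\ge(1-p^{-j})\nu$ on $p^{k-1}V_J(\calO)$. Comparing the two bounds, we
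find
\begin{equation}\label{up}
\nu\ge p^{k-1-k_0}m.
\end{equation}

Now take the largest $k$ with $C_0p^{2k}D\le T/2$. It exceeds $k_0$ if
$\kappa_2$ is large enough. Then $m\ge T/2C_0$ by \eqref{low}, and
$p^{k+1}>\sqrt{T/2C_0D}$. The lemma follows from \eqref{up}.
\end{proof}

\begin{lem}\label{lem:schwarz2}
Let $\sigma\in\QQ_{>0}$ and $M\ge0$. Let $g$ be analytic on the annulus
$|v(x)|\le\sigma$, with valuation at least $-M$ there. Suppose that the Taylor
coefficients of $g$ at $1$ of order less than $T$ have valuation at least
$T\sigma$. Then $v(g(x))\ge T\sigma/2-M$ whenever $v(x)=0$.
\end{lem}

\begin{proof}
Write $g=P+(x-1)^Tg_1$, where $P$ is the Taylor polynomial. Then $v(P)\ge0$ on
the annulus, and $v(P)\ge T\sigma$ on the unit circle. So the Gauss valuation
of $g_1$ is at least $T\sigma-M$ on the circle $v(x)=-\sigma$, and at least
$-M$ on the circle $v(x)=\sigma$. By concavity, it is at least $T\sigma/2-M$ on
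the unit circle.
\end{proof}

\subsection{The auxiliary polynomial}

\begin{prop}\label{prop:baker}
Let $A$ be an abelian variety over $\Qb$, and let $\eta\in H^1(A)$. Let $A'$ be
the largest abelian subvariety of $A$ on which $\eta$ vanishes.
\begin{enumerate}
\item Suppose that $A$ and $J$ have good reduction, and that
$\gamma\colon\bar J\to\bar A$ satisfies $\gamma^*\eta=0$. Then the composite of
$\gamma$ with the reduction of $A\to A/A'$ is zero.
\item Suppose that $A$ is totally degenerate, and that $\gamma$ is a
cocharacter with $\langle\eta,\gamma\rangle\in\Qb$. Then $\gamma$ maps to the
zero cocharacter of the torus of $A/A'$.
\end{enumerate}
\end{prop}

\begin{proof}
The class $\eta$ comes from $A/A'$. So we may assume that $A'=0$. We suppose
that $\gamma\ne0$ and derive a contradiction.

\smallskip
\emph{Step 1: the algebraic group.}
Put $G_0=A^\natural/(V_A\cap\ker\eta)$. This is $A$ or an extension of $A$ by
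$\Ga$, and $\eta$ is a non-zero linear form on $\Lie G_0$. We define a group
$G$, a hyperplane $W\subset\Lie G$ over $\Qb$, and an analytic homomorphism
$h\colon S\to G^\an$.

In case (1), replace $\gamma$ by a multiple to which (V1) applies. Let $S$ be
the generic fibre of $\widehat J^\natural$, let $G=G_0$ and $W=\ker\eta$, and
let $h$ be induced by the map of (V1).

In case (2), let $S=\Gm^\an$ and $\rho=\langle\eta,\gamma\rangle$. If $\rho=0$,
let $G=G_0$, $W=\ker\eta$ and $h(x)=(\gamma(x),0)$. If $\rho\ne0$, let
$G=G_0\times\Gm$, $W=\ker(\eta-\rho\,dx/x)$ and $h(x)=((\gamma(x),0),x)$.

In all cases $dh$ takes values in $W\otimes\Cp$. Let $\ell\ne p$ be a large
prime. Since $\gamma\ne0$, the group $\Sigma=h(S[\ell])$ has at least $\ell$
elements. They are torsion points, so they lie in $G(\Qb)$. In particular
$h\neq0$. Hence $W\ne0$, and $n=\dim G$ is at least $2$.

We claim that no non-zero connected algebraic subgroup $H\subset G_{\Cp}$ has
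its Lie algebra in $W\otimes\Cp$. Such an $H$ does not contain the factor
$\Gm$. So it contains no torus, has no non-trivial character, and lies in
$G_0$. Let $\tilde H$ be its preimage in $A^\natural$. Let $A_1$ be its image
in $A$, which is defined over $\Qb$. The map
$A_1^\natural\to A^\natural/\tilde H$ takes values in a vector group, so it is
zero. Therefore $\eta$ vanishes on $A_1$, and $A_1=0$. Now $H$ lies in the
vector part of $G_0$, on which $\eta$ is injective. So $H=0$, as claimed.

\smallskip
\emph{Step 2: the polynomial.}
Let $\bar G_0$ be $A$, or the $\PP^1$-bundle over $A$ that compactifies $G_0$.
Let $\bar G$ be $\bar G_0$ or $\bar G_0\times\PP^1$. Invariant vector fields on
$G$ extend to $\bar G$ \cite{Se}. Fix a projective embedding of $\bar G_0$, and
use the Segre embedding for $\bar G$. On $G$, the coordinates $X_i$ are then
sections of the pull-back of a line bundle $L$ on $A$.

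Let $D$ be a large integer. At least a constant times $D^n$ monomials of degree
$D$ are linearly independent on $G$. Let $T$ be the largest even integer with
$T^{n-1}\le\kappa_3D^n$, where $\kappa_3>0$ is small and independent of $\ell$.
The coordinate ring of each chart $X_i\ne0$ of $\bar G$ is stable under
invariant derivations. So a derivative of order at most $T$, along a fixed
basis of $W$, of a monomial of degree at most $D$ in the $X_j/X_i$ is a
polynomial of degree $O(T)$ and logarithmic height $O(T\log T)$. All of this is
defined over one number field.

Vanishing to order $T$ along $W$ at $0$ imposes at most $T^{n-1}$ linear
conditions. By Siegel's lemma, there is a form $f\in\ZZ[X_0,X_1,\dots]$ of
degree $D$ and logarithmic height $O(T\log T)$ that satisfies them and is not
identically zero on $G$. Put $r=\lfloor\sqrt{T/D}\rfloor$. This grows like a
positive power of $D$.

\smallskip
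\emph{Step 3: $f$ is small near $\Sigma$.}
Let $w\in W\otimes\Cp$ be small. We write $v(w)$ for the least valuation of its
coordinates. Using a fixed linear section of $\Lie A^\natural\to\Lie G_0$, we
lift the $G_0$-component of $\exp w$ to $\widehat A^\natural$ in case (1), and
to $\TT\times V_A$ in case (2). Put
\[\Theta_i(w,x)=X_i(\exp w+h(x)),\qquad s_w(x)=f(\Theta(w,x)).\]
These have the following meaning.

In case (1), extend $L$ to the abelian scheme, and multiply all the $X_i$ by
one power of $p$ so that they are integral on $\widehat A^\natural$. The lift
of $\exp w$ reduces to $0$. So $s_w$ is a section of a line bundle on
$\widehat J^\natural$ whose reduction is the pull-back of $(\gamma^*\bar L)^D$.
We trivialize it locally by pulling back local generators of $L$.

In case (2), (V3) turns the coordinates of $G_0$ into analytic functions on
$\TT\times V_A$, which $\lambda\in\Lambda$ multiplies by
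$c_\lambda\chi_\lambda(t)$. The group $\mu(\Lambda)$ lies in a closed polydisc
$V_1\subset V_A$ centered at $0$. Every $t\in\TT$ has the form $\lambda t_0$,
with $t_0$ in a fixed affinoid and $\|\lambda\|=O(1+\|v(t)\|)$. So these
functions have valuation at least $-O(1+\|v(t)\|^2)$ on $\TT\times V_1$. It
follows that $s_w$ is an analytic function on $\Gm$ and that
\begin{equation}\label{growth}
v(s_w(x))\ge-O\big(D(1+v(x)^2)\big),
\end{equation}
uniformly in $w$.

Let $t$ be integral local coordinates at the origin of $S$; in case (2) take
$t=x-1$. On a fixed small polydisc $v(w),v(t)\ge r_0$, we have
$\exp w+h(t)=\exp(w+dh(\log t))$, and the argument on the right lies in
$W\otimes\Cp$. So the analytic function $(w,t)\mapsto s_w(t)$ vanishes to order
$T$ at $(0,0)$. It has valuation at least $-O(D)$ on this polydisc. Now let
$v(w)\ge r$ and $|\alpha|<T/2$. By Cauchy's inequalities, the coefficient of
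$t^\alpha$ in $s_w$ has valuation at least
\[(r-r_0)T/2-r_0T/2-O(D),\]
and this is at least $rT/3$ when $D$ is large.

In case (1), apply Lemma~\ref{lem:schwarz1} with $T/2$ in place of $T$. In case
(2), apply Lemma~\ref{lem:schwarz2} with $T/2$ in place of $T$ and with
$\sigma=r/2$; by \eqref{growth} we can take $M=O(T)$. In both cases there is an
$\varepsilon\in(0,1)$, independent of $\ell$ and $D$, such that for large $D$
\begin{equation}\label{small}
v(s_w(Q))\ge\varepsilon rT\qquad\text{for all }Q\in S[\ell]
\text{ and }v(w)\ge r.
\end{equation}

\smallskip
\emph{Step 4: $f$ vanishes on $\Sigma$.}
In this step the implied constants may depend on $\ell$. Let $P=h(Q)\in\Sigma$,
and choose $i$ with $X_i(P)\neq0$. Put
\[f_P(w)=(f/X_i^D)(P+\exp w)=s_w(Q)/\Theta_i(w,Q)^D.\]
The valuation of $\Theta_i(w,Q)$ is constant for small $w$. By \eqref{small}
and Cauchy's inequalities,
\[v(\partial^\beta f_P(0))\ge\varepsilon rT/2-O(D)
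\qquad\text{for }|\beta|\le\varepsilon T/2.\]
These derivatives lie in a number field that does not depend on $D$, and they
have logarithmic height $O(T\log T)$ by Step~2. Since $r/\log T\to\infty$, the
product formula shows that they are zero when $D$ is large.

\smallskip
\emph{Step 5: the zero estimate.}
We use Philippon's theorem \cite[Thm.~2.1]{Ph} in the following form. Suppose
that a form of degree $D$, not identically zero on $G$, vanishes to order
greater than $nT'$ along $W$ on a finite subgroup $\Sigma$. Then there is a
connected algebraic subgroup $H\ne G$ such that
\[T'^{\,\dim W/(W\cap\Lie H)}\cdot|\Sigma/(\Sigma\cap H)|
\le C_1D^{\,n-\dim H}.\]
Here $C_1$ depends only on the embedded group $G$.

By Step 4, we may take $T'=\lfloor\varepsilon T/2n\rfloor$. If $H\ne0$, then
$\Lie H\not\subset W$ by Step~1, so the exponent of $T'$ is $n-\dim H$. This
gives $T'=O(D)$, which is false for large $D$. If $H=0$, we get
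$T'^{\,n-1}\ell\le C_1D^n$. But $T'^{\,n-1}/D^n$ tends to a positive limit that
does not depend on $\ell$. Choosing first $\ell$ and then $D$ large gives a
contradiction.
\end{proof}

\subsection{Linear independence}

\begin{proof}[Proof of Theorem A]
Suppose that
\[\sum_i\big(\alpha_iF(\xi_i)+\beta_iF'(\xi_i)\big)=\alpha_0\]
is a non-trivial relation over $\Qb$. We may assume that
$(\alpha_1,\beta_1)\ne(0,0)$. Put
$\eta_i=\alpha_i\omega+\beta_i\omega'\in H^1_\zeta(A_{\xi_i})$. Then
$\eta_1\ne0$ by Lemma~\ref{lem:prym}. Let $\gamma_i\neq0$ be attached to
$\xi_i$ by Proposition~\ref{prop:good} or Proposition~\ref{prop:toric}.

If $c\notin\ZZ$, let $A=\prod A_{\xi_i}\times B$ and
$\eta=(\eta_1,\dots,\eta_m,-\alpha_0\omega_0)$. Let
$\gamma\colon\bar B\to\bar A$ be a homomorphism that is a positive multiple of
$(\gamma_1,\dots,\gamma_m,1)$. Then $\gamma^*\eta=0$. If $c\in\ZZ$, let
$A=\prod A_{\xi_i}$, $\eta=(\eta_i)$ and $\gamma=(\gamma_i)$. Then
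$\langle\eta,\gamma\rangle=u\alpha_0\in\Qb$. In both cases
Proposition~\ref{prop:baker} applies.

Since $\eta$ is an eigenvector of $[\zeta]$, the subvariety $A'$ is a
$\zeta$-variety. The factors of $A$ are simple and pairwise non-isogenous as
$\zeta$-varieties, so $A'$ is the product of some of them. The factor
$A_{\xi_1}$ is not among these, because $\eta_1\ne0$. So the projection
$A\to A_{\xi_1}$ factors through $A/A'$. It follows that $\gamma_1=0$, which is
a contradiction.
\end{proof}

\section{The exceptional points}\label{sec:exc}

We now prove the four parts of Theorem B.

\medskip
\noindent(1) At an admissible point, $A_\xi$ is totally degenerate by
Proposition~\ref{prop:toric}. At a special point it has complex multiplication,
and hence good reduction.

\medskip
\noindent(2) The $A_z$ form a polarizable abelian scheme over
$\PP^1\setminus\{0,1,\infty\}$. By Euler's integral, the monodromy on the
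$\zeta^j$-eigenspace of $H^1$ is that of the hypergeometric equation with
parameters $(ja,jb,jc)$, up to duality. Since $F$ is not algebraic, the
monodromy is infinite. So the closure of the image of the base in the moduli
space of polarized abelian varieties is a curve.

Suppose that there are infinitely many special points. The field $\QQ(\zeta)$
has only finitely many CM types, so infinitely many of the corresponding $A_\xi$
are isogenous to each other. By \cite[Thm.~1.2]{EY}, a curve in this moduli
space that contains infinitely many CM points of one isogeny class is of Hodge
type.

A subgroup $\Gamma$ of finite index in the monodromy group is then an
arithmetic subgroup of a connected $\QQ$-simple group $H$, which acts
faithfully on $H^1$ and whose symmetric space is the upper half plane. The
group $\Gamma$ is Zariski dense in $H$, so $H$ preserves the two-dimensional
eigenspaces of $[\zeta]$. The non-compact factor of $H_\RR$ acts non-trivially,
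hence irreducibly, on one of them. The compact factors commute with it, and so
act there by scalars. The projective image of $\Gamma$ on this eigenspace is
therefore an arithmetic Fuchsian group. This contradicts the hypothesis.

\medskip
\noindent(3) Let $\gamma$ be as in Proposition~\ref{prop:good}. Apply
Proposition~\ref{prop:baker}(1) to $A=A_\xi\times B$, to
$\eta=(\omega,-F(\xi)\omega_0)$, and to a positive multiple of $(\gamma,1)$.
Suppose that $\Hom_\zeta(A_\xi,B)=0$. Then the $\zeta$-variety $A'$ is a
product $A_1\times B_1$, with $A_1\subset A_\xi$ and $B_1\subset B$. Since
$F(\xi)\ne0$, we have $B_1\ne B$, and so $B_1=0$. Thus the projection $A\to B$
factors through $A/A'$. But its composite with $(\gamma,1)$ is the identity of
$\bar B$, which is not zero.

\medskip
\noindent(4) The exponents of $\omega$ at $0,1,1/\xi,\infty$, in local
coordinates on $\PP^1$, are $b-1$, $c-b-1$, $-a$ and $a-c$. They all lie in
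$(-1,0)$. So $g(x)\omega$ is holomorphic exactly when $g$ is constant.
Similarly, $\omega_0$ is holomorphic.

Let $q\colon A_\xi\to B$ be a non-zero $\ZZ[\zeta]$-linear homomorphism. It is
surjective, and so $q^*\omega_0=\alpha\omega$ with $\alpha\in\Qb^\times$.
Proposition~\ref{prop:good} gives
\[(\bar q\gamma)^*\omega_0=\alpha F(\xi)\,\omega_0.\]
The field $\QQ(\zeta)$ has degree $2\dim\bar B$, so it is its own commutant in
$\operatorname{End}(\bar B)\otimes\QQ$. Hence $\bar q\gamma\in\QQ(\zeta)$, and
$\alpha F(\xi)\in\QQ(\zeta)$. \qed

\section{Applications}

When $c$ is an integer there are no exceptions. The following is immediate from
Theorems A and B(1), since the radius of convergence is then at most $1$.

\begin{cor}
Let $a,b\in\QQ\setminus\ZZ$, let $c$ be a positive integer, and let $p$ be any
prime. At every non-zero algebraic point $\xi$ of the open $p$-adic disc of
convergence, the numbers $F(\xi)$, $F'(\xi)$ and $F'(\xi)/F(\xi)$ are
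transcendental.
\end{cor}

Theorems A and B(2) give a finiteness statement that is uniform in the place.

\begin{cor}
Assume \eqref{irr}. Suppose that $F$ is not an algebraic function and that
$(a,b,c)$ is not arithmetic. Then there is a finite set $\mathcal E\subset\Qb$
with the following property. For every prime $p$, every embedding
$\Qb\subset\Cp$, and every admissible $\xi\notin\mathcal E$, the numbers $1$,
$F(\xi)$ and $F'(\xi)$ are linearly independent over $\Qb$.
\end{cor}

Up to finite index, a Galois conjugate of an arithmetic Fuchsian group is
either conjugate to that group or relatively compact. So the corollary applies
whenever the projective monodromy group is a Fuchsian triangle group outside
Takeuchi's finite list \cite{Ta}. An example is
$F(\frac7{156},\frac{19}{156};\frac12;z)$, whose group has signature
$(2,3,13)$.

Finally, the two algebraic values in the example of the Introduction are an
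instance of a general rule.

\begin{cor}
Let $0<a<c<1$ and $0<b<c$, and let $\xi\in\Qb\setminus\{0,1\}$. Consider the
places of $\Qb$, finite or infinite, at which $\xi$ lies in the open disc of
convergence of $F$. If $F(\xi)$ is algebraic and non-zero at one finite place
among these, then it is algebraic at all of them.
\end{cor}

\begin{proof}
By Theorem B(3), we have $\Hom_\zeta(A_\xi,B)\ne0$. This condition does not
involve the place, so Theorem B(4) settles the finite places. In the proof of
that part we saw that $\alpha\omega=q^*\omega_0$. Hence every complex period of
$\omega$ is an algebraic multiple of $\int_0^1\omega_0$. Pochhammer's contour
shows that $\int_0^1\omega$ is an algebraic multiple of such a period. So the
complex value $F(\xi)=\int_0^1\omega\big/\int_0^1\omega_0$ is algebraic.
\end{proof}

\end{document}
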